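\documentclass[10pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\def\bR{\mathbf{R}}\def\bS{\mathbf{S}}\def\bT{\mathbf{T}}\def\bZ{\mathbf{Z}}\def\bP{\mathbf{P}}
\def\cC{\mathcal{C}}\def\cD{\mathcal{D}}\def\cE{\mathcal{E}}\def\cF{\mathcal{F}}
\def\cM{\mathcal{M}}\def\cN{\mathcal{N}}\def\cR{\mathcal{R}}\def\cT{\mathcal{T}}\def\cV{\mathcal{V}}
\def\fh{\mathfrak{h}}\def\fs{\mathfrak{s}}
\def\eps{\epsilon}\def\ka{\kappa}\def\si{\sigma}\def\om{\omega}
\def\d{\partial}\def\grad{\nabla}\def\dd{\mathrm{d}}\def\one{\mathbf{1}}
\def\la{\langle}\def\ra{\rangle}
\def\lA{\langle\!\langle}\def\rA{\rangle\!\rangle}
\def\wto{\rightharpoonup}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Span}{\operatorname{Span}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
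\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[The Vlasov-Navier-Stokes Limit for Large Data]{The Vlasov-Navier-Stokes Limit of a Binary Boltzmann System for Large Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that renormalized solutions of the Boltzmann system for a mixture of gas molecules and heavy particles converge to weak solutions of the incompressible Vlasov-Navier-Stokes system satisfying the energy inequality. The convergence holds along subsequences and globally in time. The data may be arbitrarily large: we assume only that their scaled free energy is bounded and that the initial particle distributions converge weakly in $L^1$. The thermal speed ratio $\eps$ and the mass ratio $\eta$ need only satisfy $\eps\to0$ and $\eta/\eps^2\to0$. If $\eta/\eps^2$ has a positive limit, we obtain the Vlasov-Fokker-Planck-Navier-Stokes system instead. The molecules may collide elastically with the particles, or be diffusely reflected by particles at the temperature of the gas. For these interactions, the formal limit theorem of Bernard, Desvillettes, Golse and Ricci thus becomes an unconditional result.
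\end{abstract}

\maketitle

\section{Introduction}

In a thin spray, droplets or dust particles occupy a negligible fraction of the volume, but exchange momentum with the surrounding gas by friction. A standard model couples the distribution function $F\equiv F(t,x,v)\ge0$ of the particles to the velocity field $u\equiv u(t,x)$ of the gas:
\be\label{VNS}
\left\{
\begin{aligned}
&\d_tF+v\cdot\grad_xF=\ka\Div_v((v-u)F+\si\grad_vF)\,,\\
&\d_tu+\Div_x(u\otimes u)+\grad_xp=\nu\Delta_xu+\ka\int_{\bR^3}(v-u)F\,\dd v\,,\\
&\Div_xu=0\,.
\end{aligned}
\right.
\ee
Here $\nu>0$ is the viscosity, $\ka>0$ is the friction coefficient, and $\si\ge0$ measures the Brownian agitation of the particles. The case $\si=0$ is the Vlasov-Navier-Stokes system, for which global weak solutions with bounded $F$ were constructed in \cite{BDGM}.

Homogenization of a fluid containing many rigid spheres accounts for the friction term when the distribution of the spheres is prescribed \cite{DGR}. To obtain the coupled system, Bernard, Desvillettes, Golse and Ricci \cite{BDGR} started from two Boltzmann equations, one for the particles and one for the molecules. These involve the ratio $\eps$ of the thermal speeds of the two species and the ratio $\eta$ of their masses. The main theorem of \cite{BDGR} identifies the limit as \eqref{VNS} with $\si=0$ when $\eps\to0$ and $\eta/\eps^2\to0$. It is a formal theorem in the sense of \cite{BGL1}. It assumes that the solutions are smooth, that the particle distributions satisfy a uniform weighted $L^\infty$ bound, and that the fluctuations of the gas are bounded in $L^2$ with strongly convergent velocity averages. It also assumes that a certain Chapman-Enskog function is bounded. In their conclusion, the authors suggest that a complete proof might be found along the lines of the work of Golse and Saint-Raymond \cite{GSR1,GSR2} on a single gas.

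The closest rigorous result that we know of is due to Li and Xiong \cite{LX}. It concerns small, smooth solutions in the whole space, for elastic hard spheres, under the restriction $\eps^3\lesssim\eta\ll\eps^2$. Smallness is measured there with the inverse of a Gaussian weight of variance $\eta/\eps^2$. This confines the particles to velocities of order $\sqrt\eta/\eps\to0$, and excludes any fixed nonzero initial density $F^{in}(x,v)$.

We prove the theorem suggested in \cite{BDGR}, in the periodic box considered there. No smallness, no regularity, no lower bound on $\eta$ and no bound on the Chapman-Enskog function is required. The result holds whenever $\eta/\eps^2\to\si\in[0,\infty)$, and it includes the temperature equation and the energy inequality.

The main obstacle is that the entropy of the particles enters the free energy with the factor $\eta/\eps^2$. When $\si=0$, the free energy therefore does not prevent the particles from concentrating, and the product $uF$ is out of control. The maximum principle of the Vlasov equation is not available either, since a renormalized solution may have a very large gas density on a small set. We remove the particles at a rate equal to the excess compression that they undergo. The remaining particles have a bounded distribution function, and they carry almost all the mass. The friction force is then handled separately: it is uniformly integrable because of the entropy production, so that it suffices to identify it in measure.

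For the gas we follow the program of Bardos, Golse and Levermore \cite{BGL2}, in the form given to it in \cite{GSR2}; see also \cite{LevMas}. The square root fluctuation and the relaxation estimate come from \cite{GSR2}, the dispersion argument from \cite{GSR0}, and the treatment of acoustic waves from \cite{LM}. Since the gas equation has a source term, the theorem of \cite{GSR2} cannot be quoted, and we give complete proofs. The expansion of the deflection term goes back to \cite{DegLuc,BDGR}.

Section \ref{S-2} describes the Boltzmann system and its renormalized solutions. Section \ref{S-3} lists our assumptions on the gas-particle interaction, checks them for the two models, and proves that solutions exist. The main result, Theorem \ref{T-Main}, is stated and proved in section \ref{S-4}. Section \ref{S-5} discusses its hypotheses.

\section{Boltzmann Equations for Multicomponent Gases}\label{S-2}

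\subsection{The scaled Boltzmann system}

Let $\bT^3=\bR^3/\bZ^3$, $Q_T=(0,T)\times\bT^3$ and $\eps,\eta\in(0,\frac12]$. The distribution functions $F(t,x,v)$ of the particles and $f(t,x,w)$ of the molecules satisfy the dimensionless system of \cite{BDGR}:
\be\label{Sys}
\left\{
\begin{aligned}
&\d_tF+v\cdot\grad_xF=\frac1\eta\cD(F,f)\,,\\
&\d_tf+\frac1\eps w\cdot\grad_xf=\cR(f,F)+\frac1{\eps^2}\cC(f)\,.
\end{aligned}
\right.
\ee
We set
$$
M(w)=(2\pi)^{-3/2}e^{-|w|^2/2}\,,\qquad\la\phi\ra=\int_{\bR^3}\phi M\,\dd w\,,\qquad\|\phi\|=\la\phi^2\ra^{1/2}\,.
$$
The orthogonal projection of $L^2(M\dd w)$ on $\cN=\Span\{1,w_1,w_2,w_3,|w|^2\}$ is denoted by $\Pi$, and the Leray projection on divergence-free fields on $\bT^3$ by $\bP$.

\subsection{The collision integral for gas molecules}

With $w'=w-((w-w_*)\cdot\om)\om$ and $w'_*=w_*+((w-w_*)\cdot\om)\om$, and the usual abbreviations,
$$
\cC(f)=\iint_{\bR^3\times\bS^2}(f'f'_*-ff_*)\,c(w-w_*,\om)\,\dd w_*\dd\om\,.
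$$
The kernel $c(z,\om)$ depends only on $|z|$ and on $\varsigma=|z\cdot\om|/|z|$. We assume that
\be\label{Cut}
0<c(z,\om)\le c_*(1+|z|)\,,\qquad\int_{\bS^2}\varsigma\,c(z,\om)\,\dd\om\ge\frac1{c_*}\frac{|z|}{1+|z|}\quad\text{a.e.}
\ee
The lower bound differs from that of \cite{BDGR} by the factor $\varsigma$. It holds for hard spheres, and for all kernels $|z|^\alpha c_1(\varsigma)$ with $0\le\alpha\le1$ and $c_1$ bounded and a.e.\ positive. We write
$$
\dd\mu=cMM_*\,\dd w\dd w_*\dd\om\,,\qquad\lA\Phi\rA=\int\Phi\,\dd\mu\,,\qquad[\phi]=\phi+\phi_*-\phi'-\phi'_*\,.
$$
The measure $\mu$ is invariant under the exchange of $w$ and $w_*$, and under the exchange of primed and unprimed velocities.

The kernel $\tilde c=\varsigma c/(1+\int\varsigma c\,\dd\om)$ satisfies $\tilde c\le c$ and $\int\tilde c\,\dd\om\le1$. It also satisfies Grad's cutoff conditions $0<\tilde c\le C(1+|z|)\varsigma$ and $\int\tilde c\,\dd\om\ge|z|/(C(1+|z|))$. The spectral gap theorem of Hilbert and Grad (\cite{Grad}; see \cite[\S2]{GSR2}) therefore applies, and reads as follows.

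\begin{theorem}\label{T-Gap}
For all $\phi\in L^2(M\dd w)$,
$$
\|\phi-\Pi\phi\|^2\le C\iiint[\phi]^2\,\tilde c\,MM_*\,\dd w\dd w_*\dd\om\,.
$$
\end{theorem}

Let $\cV$ be the completion of $\{\phi\in L^2((1+|w|)M\dd w):\Pi\phi=0\}$ for the norm $\lA[\phi]^2\rA^{1/2}$. By Theorem \ref{T-Gap}, $\cV\subset L^2(M\dd w)$. The components of
$$
A(w)=w\otimes w-\tfrac13|w|^2I\,,\qquad B(w)=\tfrac12(|w|^2-5)w
$$
are orthogonal to $\cN$. For $\zeta=A$ or $B$, the Riesz theorem gives a unique $\tilde\zeta$ with components in $\cV$ such that
\be\label{Tilde}
\tfrac14\lA[\tilde\zeta][\phi]\rA=\la\zeta\phi\ra\quad\text{for all }\phi\in\cV+\cN\,.
\ee
This is the weak form of $\mathcal L\tilde\zeta=\zeta$, where $\mathcal L$ is the linearized collision operator. By uniqueness, $\tilde\zeta$ transforms like $\zeta$ under $O_3(\bR)$. Hence
\be\label{Nu}
\la\tilde A_{ij}A_{kl}\ra=\nu(\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}-\tfrac23\delta_{ij}\delta_{kl})\,,\qquad\la\tilde B_iB_j\ra=\tfrac52\nu'\delta_{ij}\,,
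\ee
with $\nu=\frac1{10}\la\tilde A:A\ra>0$ and $\nu'=\frac2{15}\la\tilde B\cdot B\ra>0$.

\subsection{The collision integrals $\cD$ and $\cR$}

The relative velocity of a molecule and a particle is always denoted by $z=w-\eps v$. A collision changes $z$ into $z'$ at a rate given by a nonnegative kernel $k_\eta(z,\dd z')$, and preserves $\eps v+\eta w$. The outgoing velocities are thus
$$
v''=v+\delta(z-z')\,,\qquad w''=w-\frac{z-z'}{1+\eta}\,,\qquad\text{where }\delta=\frac{\eta}{\eps(1+\eta)}\,.
$$
Set $M_\eta(z)=M(z/\sqrt{1+\eta})$ and
$$
X=F(v)f(w)\,,\qquad X''=\frac{M_\eta(z)}{M_\eta(z')}F(v'')f(w'')\,,\qquad\dd m=k_\eta(z,\dd z')\,\dd v\dd w\,.
$$
The collision integrals are
\be\label{DR}
\begin{aligned}
\cD(F,f)(v)&=\iint(X''-X)\,k_\eta(z,\dd z')\,\dd w\,,\\
\cR(f,F)(w)&=\iint(X''-X)\,k_\eta(z,\dd z')\,\dd v\,.
\end{aligned}
\ee
The gain term of $\cD$, which is the part containing $X''$, is denoted by $\cD^+$.

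The two models of \cite{BDGR} are as follows. For \emph{elastic collisions},
\be\label{Ela}
\int\phi(z')k_\eta(z,\dd z')=\int_{\bS^2}\phi(z-2(z\cdot\om)\om)\,b(z,\om)\,\dd\om\,,
\ee
where $b$ depends only on $|z|$ and $\varsigma$. For the \emph{inelastic model} of Charles \cite{Charles}, in which the molecules are diffusely reflected, $k_\eta(z,\dd z')=k_\eta(z,z')\dd z'$ with
\be\label{Ine}
k_\eta(z,z')=\frac{\beta^4}{2\pi^2}e^{-\beta^2|z'|^2/2}\int_{\bS^2}(-z\cdot n)_+(z'\cdot n)_+\,\dd n\,.
\ee
We take $\beta^2=1/(1+\eta)$. This means that $M$ is in thermal equilibrium with the surface of the particles; see section \ref{S-5} for other values of $\beta$.

\subsection{Free energy and renormalized solutions}

Let $G=f/M$ and $\fh(G)=G\ln G-G+1$. The free energy is
$$
\cE=\frac1{\eps^2}\int_{\bT^3}\la\fh(G)\ra\,\dd x+\iint_{\bT^3\times\bR^3}\Big(\frac{|v|^2}2F+\frac\eta{\eps^2}F\ln F\Big)\dd x\dd v\,,
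$$
and its dissipation is measured by
$$
q=\frac{\sqrt{G'G'_*}-\sqrt{GG_*}}{\eps^2}\,,\qquad r=\frac{\sqrt{X''}-\sqrt X}\eps\,.
$$
Nonnegative initial data are called \emph{admissible} if $\fh(f^{in}/M)M$ and $(1+|v|^2+|\ln F^{in}|)F^{in}$ are integrable. Their free energy is denoted by $\cE^{in}$.

\begin{definition}\label{D-Ren}
A renormalized solution of \eqref{Sys} with admissible data is a pair of nonnegative functions $F,f$, with mass and kinetic energy bounded in time, such that

(i) along almost every characteristic of each transport operator, the gain and loss terms are locally integrable in time, and the equation holds in integrated form with the given initial value;

(ii) $\iint F(t)\,\dd x\dd v=\iint F^{in}\dd x\dd v$ for a.e.\ $t>0$;

(iii) for a.e.\ $t>0$,
\be\label{HThm}
\cE(t)+\int_{Q_t}\Big(\lA q^2\rA+2\int r^2\dd m\Big)\dd x\dd s\le\cE^{in}\,.
\ee
\end{definition}

Condition (i) is the mild formulation of DiPerna and Lions, which is equivalent to the renormalized one \cite{DPL}. We use only (i). No local conservation law is assumed.

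We shall need velocity averaging \cite{DLM,PS} in the following form.

\begin{theorem}\label{T-Avg}
Let $\varphi_n$ be bounded in $L^2_{loc}(Q_T\times\bR^3)$, and let $(\d_t+v\cdot\grad_x)\varphi_n$ be bounded in $L^1_{loc}(Q_T;H^{-j}_{loc}(\bR^3))$ for some $j$. Then $\int\varphi_n\zeta\,\dd v$ is relatively compact in $L^1_{loc}(Q_T)$ for each $\zeta\in C^\infty_c(\bR^3)$.
\end{theorem}

Indeed, after localization, the right hand side of the transport equation is compact in $W^{-1,p}_{t,x}W^{-j-2,p}_v$ for $1<p<4/3$, which is the setting of \cite{PS}.

\section{Assumptions on the Kernel $k_\eta$}\label{S-3}

Define a measure on $\bR^3\times\bR^3$ by $\dd\lambda_\eta=M_\eta(z)k_\eta(z,\dd z')\dd z$. The constants below are independent of $\eps$ and $\eta$.

\medskip\noindent
\textbf{Assumption (A1).} The measure $\lambda_\eta$ is invariant under $(z,z')\mapsto(z',z)$, and under $(z,z')\mapsto(Oz,Oz')$ for all $O\in O_3(\bR)$.

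\medskip\noindent
\textbf{Assumption (A2).} For $0\le j\le3$, one has $\int|z'|^jk_\eta(z,\dd z')\le C(1+|z|)^{j+1}$.

\medskip\noindent
\textbf{Assumption (A3).} For all $f\ge0$ with finite mass and energy,
$$
\cD(1,f)(v)\le C\eta\int_{\bR^3}(1+|w-\eps v|^2)f(w)\,\dd w\,.
$$

\medskip\noindent
\textbf{Assumption (A4).} As $\eta\to0$, the measure $\lambda_\eta$ converges weakly to a measure $\lambda_0$ which is not carried by the diagonal $z=z'$.

\medskip
By (A1) and (A2), the moments of $\lambda_\eta$ of every order are bounded. Hence (A4) extends to continuous test functions with polynomial growth. We set
\be\label{Kappa}
\ka=\tfrac16\iint|z-z'|^2\dd\lambda_0>0\,,\qquad\ka'=\tfrac18\iint(|z|^2-|z'|^2)^2\dd\lambda_0\ge0\,.
\ee
By (A1), the moments of $\lambda_0$ of odd order vanish, and
\be\label{Iso}
\iint z\otimes(z-z')\,\dd\lambda_0=\tfrac12\iint(z-z')^{\otimes2}\dd\lambda_0=\ka I\,.
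\ee
In particular, $\ka$ is the friction coefficient of \cite{BDGR}. For elastic collisions, $\ka'=0$.

The involution $(v,z,z')\mapsto(v'',z',z)$ preserves $\dd v\dd\lambda_\eta$. Writing $\Psi''=\Psi(v'',z',z)$, we obtain
\be\label{Sym}
\int\Psi X''\dd m=\int\Psi''X\,\dd m\,.
\ee
Thus $\int\phi\,\cD(F,f)\dd v=\int(\phi(v'')-\phi(v))X\dd m$, and similarly for $\cR$, so that \eqref{DR} agrees with the collision integrals of \cite{BDGR}. Moreover,
$$
\ln G+\ln F+\frac{\eps^2|v|^2}{2\eta}=\ln\frac{X}{M_\eta(z)}+\frac{|\eps v+\eta w|^2}{2\eta(1+\eta)}\,,
$$
and the last term is unchanged by a collision. Sufficiently regular solutions therefore satisfy
\be\label{HId}
\begin{aligned}
-\frac{\dd\cE}{\dd t}={}&\frac1{4\eps^4}\iint(G'G'_*-GG_*)\ln\frac{G'G'_*}{GG_*}\,\dd\mu\dd x\\
&+\frac1{2\eps^2}\iint(X''-X)\ln\frac{X''}X\,\dd m\dd x\,.
\end{aligned}
\ee
This implies \eqref{HThm}, because $(a-b)\ln(a/b)\ge4(\sqrt a-\sqrt b)^2$.

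\subsection{Verification of (A1)--(A4) for the elastic collision model}

\begin{proposition}
Let $0\le b\le C(1+|z|)$ be not a.e.\ zero. Assume that $b$ is locally Lipschitz in $z\ne0$, with $|z||\grad_zb|\le C(1+|z|^2)$. Then \eqref{Ela} satisfies (A1)--(A4).
\end{proposition}

This covers hard spheres and the elastic kernels of \cite{BDGR}.

\begin{proof}
For fixed $\om$, the map $z\mapsto z'$ is a reflection which preserves $b$. This gives (A1), (A2) and (A4). Split each vector into its components parallel and orthogonal to $\om$, and set $\tau=\frac{1+\eta}{1-\eta}$. Then $w''-\eps v=z_\perp-z_\parallel/\tau$. Taking this vector as a new variable $y$, we find
$$
\cD(1,f)(v)=\iint f(\eps v+y)\big(\tau b(y_\perp+\tau y_\parallel,\om)-b(y,\om)\big)\dd y\dd\om\,.
$$
The last factor is at most $C(\tau-1)(1+|y|^2)$, which proves (A3).
\end{proof}

\subsection{Verification of (A1)--(A4) for the inelastic collision model}

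\begin{proposition}
The kernel \eqref{Ine} with $\beta^2=1/(1+\eta)$ satisfies (A1)--(A4).
\end{proposition}

\begin{proof}
The substitution $n\mapsto-n$ shows that $M_\eta(z)k_\eta(z,z')$ is symmetric. Isotropy, (A2) and (A4) are clear from the formula. By symmetry,
$$
\begin{aligned}
\cD^+(1,f)(v)&=\iint f\Big(\eps v+\frac{z+\eta z'}{1+\eta}\Big)k_\eta(z,z')\,\dd z\dd z'\\
&=(1+\eta)^3\iint f(\eps v+y)\,k_\eta(y+\eta(y-z'),z')\,\dd y\dd z'\,.
\end{aligned}
$$
Since $|k_\eta(y_1,z')-k_\eta(y_2,z')|\le C|y_1-y_2||z'|e^{-|z'|^2/3}$, this exceeds the loss term by at most $C\eta\int f(\eps v+y)(1+|y|)\dd y$.
\end{proof}

\subsection{Existence of renormalized solutions}

The next result is proved by the method of \cite{DPL,Lions}. Mixtures in the whole space are treated in \cite{LN}. We include the argument because our setting is different.

\begin{proposition}\label{P-Exist}
Under \eqref{Cut}, (A1) and (A2), the system \eqref{Sys} has a renormalized solution for all admissible data.
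\end{proposition}

\begin{proof}
\emph{Approximation.} For $l\ge1$, take the data $\min(F^{in},l)+M/l$ and $\min(f^{in},l)+M/l$, whose free energy tends to $\cE^{in}$. Insert in \eqref{DR} the factor
$$
\vartheta_l=\one_{|v|,|w|,|v''|,|w''|\le l}\Big(1+\frac{X+X''}{lM_\eta(z)}\Big)^{-1}\,,
$$
which is invariant under the collision involution. Insert in $\cC$ the analogous factor built on $ff_*+f'f'_*$. The truncated collision integrals are bounded, and locally Lipschitz on nonnegative functions in $L^\infty$. Picard iteration along characteristics gives a global solution $(F_l,f_l)$. It is freely transported outside the ball of radius $l$. Inside that ball, it is bounded above and away from $0$ on finite time intervals. Hence mass is conserved, and \eqref{HId} holds with the truncation factors inserted. The masses, energies and entropies of both species are therefore bounded.

\emph{Compactness.} Write either equation as $D\varphi_l=\Gamma_l-\varphi_lL_l$, where $\varphi_l$ is $F_l$ or $f_l$, the operator $D$ is the transport operator, and $\Gamma_l$ is the gain term. Set
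$$
\varrho_l=1+\int(1+|v|)F_l\,\dd v+\int(1+|w|)f_l\,\dd w\,.
$$
This sequence is uniformly integrable, and $L_l\le C\varrho_l$ for bounded velocities. For $K>1$ one has $X''\le KX+(X''-X)\ln(X''/X)/\ln K$, and likewise for $\cC$. Hence $\Gamma_l/(1+\alpha\varphi_l)$ is locally uniformly integrable for each $\alpha>0$.

Theorem \ref{T-Avg} applies to $\beta_\alpha(\varphi_l)=\alpha^{-1}\ln(1+\alpha\varphi_l)$, which is also weakly equicontinuous in time. As $\alpha\to0$, this function tends to $\varphi_l$ in $L^1$, uniformly in $l$ and $t$. Along a subsequence, we thus have $\varphi_l(t)\wto\varphi(t)$ in $L^1$ for all $t$, and velocity averages with weights of at most linear growth converge in $L^1(Q_T)$. In particular, $\varrho_l\to\varrho$ in $L^1(Q_T)$, and a.e.\ after extraction.

The sequence $(1+|v|)(1+|w|)F_l(v)f_l(w)/\varrho_l$ is uniformly integrable and tight. Its weak limit is identified by testing with tensor products. By (A2) and \eqref{Sym},
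$$
X_l/\varrho_l\wto X/\varrho\quad\text{and}\quad X''_l/\varrho_l\wto X''/\varrho\quad\text{in }L^1(\dd m\dd x\dd t)\,.
$$
It follows that $\vartheta_l\to1$ locally in measure. The same holds for the products occurring in $\cC$. Consequently, $\Gamma_l/\varrho_l\wto\Gamma/\varrho$ in $L^1$ and $L_l\to L$ in $L^1_{loc}$, where $\Gamma$ and $L$ are the untruncated gain term and collision frequency of the limit.

\emph{The equation.} For $1/\alpha\in\mathbf N$, let $\bar\beta_\alpha$, $\bar\ell_\alpha$ and $\bar\Gamma_\alpha$ be weak limits of $\beta_\alpha(\varphi_l)$, $\varphi_l/(1+\alpha\varphi_l)$ and $\Gamma_l/(1+\alpha\varphi_l)$. Then $D\bar\beta_\alpha=\bar\Gamma_\alpha-\bar\ell_\alpha L$, with initial value $\beta_\alpha(\varphi^{in})$, and $\bar\ell_\alpha\le\bar\beta_\alpha\le\varphi$. As $\alpha\downarrow0$, the functions $\bar\ell_\alpha$ and $\bar\beta_\alpha$ increase to $\varphi$. Also $\bar\Gamma_\alpha\uparrow\Gamma$, by the uniform integrability of $\Gamma_l/\varrho_l$. Along a.e.\ characteristic, $\bar\beta_\alpha\exp(\int_0^tL)$ is nondecreasing, so that $\bar\beta_\alpha(t)\le\varphi(T)\exp(\int_0^TL)<\infty$ for $t\le T$. Monotone convergence gives (i).

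Property (ii) follows from the weak convergence. For (iii), note that $\cE$ is weakly lower semicontinuous, and that $(\sqrt a-\sqrt b)^2$ is convex and homogeneous of degree one. Apply this to the weakly convergent pair $\min(1,K/\varrho_l)\vartheta_l(X_l,X''_l)$ and to its analogue for $\cC$, and let $K\to\infty$.
\end{proof}

\section{Passage to the Limit}\label{S-4}

\subsection{Statement of the main result}

\begin{theorem}\label{T-Main}
Assume \eqref{Cut} and (A1)--(A4), and let
$$
\eps_n\to0\,,\qquad\eta_n/\eps_n^2\to\si\in[0,\infty)\,.
$$
Let $(F_n,f_n)$ be any renormalized solutions of \eqref{Sys} with parameters $\eps_n,\eta_n$ and admissible data such that
\be\label{Data}
\sup_n\cE^{in}_n<\infty\,,\qquad F^{in}_n\wto F^{in}\ \text{ weakly in }L^1(\bT^3\times\bR^3)\,.
\ee
Write $f_n=M(1+\eps_ng_n)$. Then there is a subsequence along which $\Pi g_n^{in}$ converges in the sense of distributions to some $g^{in}$, and the following holds for all $T>0$.

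(a) $F_n\wto F$ in $L^1(Q_T\times\bR^3)$, and $\int F_n\zeta\,\dd v\to\int F\zeta\,\dd v$ strongly in $L^1(Q_T)$ for each continuous $\zeta(v)=o(|v|^2)$. Moreover,
$$
g_n\wto g=\rho+u\cdot w+\theta\,\tfrac12(|w|^2-3)\quad\text{in }L^1(Q_T\times\bR^3;(1+|w|^2)M\dd w\dd x\dd t)\,.
$$

(b) The limits satisfy $(1+|v|^2)F\in L^\infty_tL^1_{x,v}$ and $\rho,u,\theta\in L^\infty_tL^2_x$, while $\grad_xu,\grad_x\theta\in L^2(Q_T)$ and $uF,\,\ka'\theta F\in L^1(Q_T\times\bR^3)$. The pair $(F,u)$ solves \eqref{VNS} in the sense of distributions, with initial data $(F^{in},\bP\la wg^{in}\ra)$ and with $\nu,\ka$ given by \eqref{Nu} and \eqref{Kappa}.

(c) For a.e.\ $t>0$,
\be\label{Energy}
\begin{aligned}
&\int_{\bT^3}\tfrac12|u(t)|^2\dd x+\iint_{\bT^3\times\bR^3}(\tfrac12|v|^2F+\si F\ln F)(t)\,\dd x\dd v\\
&\qquad+\int_{Q_t}\Big(\nu|\grad_xu|^2+\ka\int_{\bR^3}\frac{|(v-u)F+\si\grad_vF|^2}F\dd v\Big)\dd x\dd s\le\varlimsup_{n\to\infty}\cE^{in}_n\,.
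\end{aligned}
\ee

(d) One has $\grad_x(\rho+\theta)=0$, $\int\rho\,\dd x=\int\la g^{in}\ra\dd x$, and
\be\label{Temp}
\d_t(\tfrac32\theta-\rho)+\tfrac52\Div_x(u\theta-\nu'\grad_x\theta)=-\ka'\theta\int_{\bR^3}F\,\dd v\,,
\ee
where $\frac32\theta-\rho$ has the initial value $\la\frac12(|w|^2-5)g^{in}\ra$.
\end{theorem}

The term $\si F\ln F$ is omitted if $\si=0$. For elastic collisions, (d) says that $\rho+\theta$ is constant and that $\d_t\theta+\Div_x(u\theta)=\nu'\Delta_x\theta$.

For example, take any $F_n^{in}=F^{in}$ with finite mass, energy and entropy, and $f_n^{in}=M(w-\eps_nu^{in}(x))$ with $u^{in}\in L^2(\bT^3)$ divergence-free. Solutions exist by Proposition \ref{P-Exist}. The right hand side of \eqref{Energy} is then the initial free energy of $(F,u)$, so that the limit is a weak solution in the sense of Leray.

\subsection{Proof of Theorem \ref{T-Main}}

We omit the index $n$ from $\eps,\eta,\delta,f,G,X,q,r$, and from the functions $h,\fs,g^\flat,a$ defined below. We write $k=k_{\eta_n}$. Subsequences are extracted without relabelling. The symbols $O(\cdot)_{L^p}$ and $o(1)_{L^p}$ refer to $L^p(Q_T)$, with $T$ arbitrary. Set
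$$
h=\tfrac2\eps(\sqrt G-1)\,,\quad\bar h=\Pi h\,,\quad h^\perp=h-\bar h\,,\quad\fs=\eps^{-2}\la\fh(G)\ra\,,\quad R=|\ln\eps|\,.
$$
Thus $g_n=h+\frac\eps4h^2$ and $\delta=O(\eps)$.

Since $F\ln F\ge-\alpha|v|^2F-e^{-\alpha|v|^2}$ for every $\alpha>0$, the inequality \eqref{HThm} and the hypothesis \eqref{Data} give
\be\label{Bounds}
\operatorname*{ess\,sup}_t\int_{\bT^3}\Big(\fs+\int(1+|v|^2)F_n\dd v\Big)\dd x+\int_{Q_\infty}\Big(\lA q^2\rA+\int r^2\dd m\Big)\dd x\dd t\le C\,.
\ee
We use the elementary inequalities
\be\label{Elem}
\eps^2h^2\le4\fh(G)\,,\qquad\eps^2h^2\le\frac{8\fh(G)}{\ln G}\ \text{ if }G\ge e^2\,,\qquad Gy\le\fh(G)+e^y-1\,.
\ee
The first shows that $h$ is bounded in $L^\infty_tL^2(M\dd w\dd x)$. The last, with $y=|w|^2/4$, gives
\be\label{Tail}
\int_{|w|>R}|w|^2f\,\dd w\le C\eps^2(1+\fs)\,.
\ee

\subsubsection{Step 1: Asymptotic form of the molecular distribution function}

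\begin{proposition}\label{P-Relax}
One has $\|h^\perp\|=O(\eps)_{L^1}$, $\la(1+|w|^2)h^2\ra=O(1)_{L^1}$ and
\be\label{gh}
\la(1+|w|^2)|g_n-\bar h|\ra=O(\eps)_{L^1}\,.
\ee
\end{proposition}

\begin{proof}
Substituting $\sqrt G=1+\frac\eps2h$ in the definition of $q$ gives
\be\label{Id}
\tfrac1\eps[h]=\tfrac12(h'h'_*-hh_*)-2q\,.
\ee
By Theorem \ref{T-Gap}, and since $\int\tilde c\,\dd\om\le1$, we have $\|h^\perp\|\le C\eps(\|h\|^2+\lA q^2\rA^{1/2})$. This is the first bound.

Next, $h^2\le\bar h^2+2|h||h^\perp|$. Where $\ln G\le2+|w|^2/4$, this gives
$$
h^2\le\bar h^2+Ce^{|w|^2/8}|h^\perp|/\eps\,.
$$
Elsewhere, $(1+|w|^2)h^2\le C\fh(G)/\eps^2$ by \eqref{Elem}. The Cauchy-Schwarz inequality yields
$$
\la(1+|w|^2)h^2\ra\le C(\|h\|^2+\|h^\perp\|/\eps+\fs)\,,
$$
which is the second bound. Finally, $g_n-\bar h=h^\perp+\frac\eps4h^2$.
\end{proof}

Let $g$ be a weak-$*$ limit of $\bar h$ in $L^\infty_tL^2(M\dd w\dd x)$. It takes its values in $\cN$, and \eqref{gh} proves the statement on $g_n$ in (a).

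\subsubsection{Step 2: Compactness for the gas}

Choose a smooth function $\gamma:\bR_+\to[0,1]$ equal to $1$ on $[0,\frac32]$ and to $0$ on $[2,\infty)$. We abbreviate $\gamma(G)$ to $\gamma$, and set
$$
g^\flat=\frac1\eps\int_1^G\gamma(y)\,\dd y\,.
$$
The quantities $|g^\flat|$ and $\min(|h|,1/\eps)$ are comparable, and
\be\label{Flat}
\min(|h|,1/\eps)^2\le\bar h^2+2|h^\perp|/\eps\,.
\ee
By the chain rule along characteristics,
\be\label{Ren}
\begin{aligned}
(\eps\d_t+w\cdot\grad_x)g^\flat={}&\gamma\iint(\eps^2q^2+2q\sqrt{GG_*})\,cM_*\,\dd w_*\dd\om\\
&+\frac\gamma M\iint(\eps^2r^2+2\eps r\sqrt X)\,k(z,\dd z')\,\dd v\,.
\end{aligned}
\ee
Write $\sqrt{G_*}=1+\frac\eps2h_*$, and use \eqref{Bounds}, Proposition \ref{P-Relax} and $\gamma^2G\le2$. For each ball $B_V=\{|w|<V\}$, the right hand side of \eqref{Ren} is then of the form
\be\label{Source}
2\gamma\sqrt G\iint q\,cM_*\,\dd w_*\dd\om+O(\eps)_{L^1(Q_T\times B_V)}\,,
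\ee
and the first term is bounded in $L^2(Q_T\times B_V)$. In particular, \eqref{Ren} holds in the sense of distributions, with its initial condition.

Since $g^\flat$ is bounded in $L^2$, and by $C/\eps$ pointwise, $(\eps\d_t+w\cdot\grad_x)\psi$ is bounded in $L^1(Q_T\times B_V)$ both for $\psi=g^\flat$ and for $\psi=(g^\flat)^2$. Thus, for $0<s<1$,
\be\label{Shift}
\|\psi(t+\eps s,x+sw,w)-\psi(t,x,w)\|_{L^1(Q_T\times B_V)}\le C_Vs\,.
\ee

\begin{proposition}\label{P-Comp}
(i) The sequence $\|h\|^2$ is uniformly integrable on $Q_T$, and $\la(1+|w|)(h^\perp)^2\ra=o(1)_{L^1}$.

(ii) If $\Theta$ is continuous and $|\Theta(G)|\le C/(1+\sqrt G)$, then for every $j$,
$$
\big\la(1+|w|)^j(\Theta(G)h-\Theta(1)\bar h)^2\big\ra=o(1)_{L^1}\,.
$$

(iii) Let $S_N$ be the projection on the Fourier modes in $x$ of size at most $N$. Then
$$
\lim_{N\to\infty}\varlimsup_{n\to\infty}\int_{Q_T}\|\bar h-S_N\bar h\|^2\dd x\dd t=0\,.
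$$
\end{proposition}

\begin{proof}
(i) Let $E=\{(t,x)\in Q_T:\|h\|^2>L\}$. Almost every time section of $E$ has measure at most $C/L$. For $K\ge e^2$,
$$
\|h\|^2\le\frac{\la|w|^2h^2\ra}{V^2}+\frac{8\fs}{\ln K}+C_K\int_{B_V}\psi\,\dd w\,,\qquad\psi=(g^\flat)^2\,.
$$
The first two terms are small in $L^1(Q_T)$ when $V$ and $K$ are large. It therefore suffices to show that $\int_E\int_{B_V}\psi\to0$ as $L\to\infty$, uniformly in $n$.

By \eqref{Flat} and Proposition \ref{P-Relax}, $\psi$ is bounded in $L^1(Q_{T+1};L^2(B_V))$. If $2sV<1$, the set of $w\in B_V$ such that $(t-\eps s,x-sw)\in E$ has measure at most $C/(s^3L)$. Hence \eqref{Shift} and the Cauchy-Schwarz inequality in $w$ give
$$
\int_E\int_{B_V}\psi\le C_Vs+\int_{Q_{T+1}}\int_{B_V}\one_E(t-\eps s,x-sw)\,\psi\le C_V\big(s+(s^3L)^{-1/2}\big)\,.
$$
Let $L\to\infty$, and then $s\to0$. This proves the uniform integrability.

Since $\|h^\perp\|\le\|h\|$ and $\|h^\perp\|\to0$ in measure, we get $\|h^\perp\|=o(1)_{L^2}$. The weight $1+|w|$ is added by interpolation with Proposition \ref{P-Relax}.

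(ii) The function in parentheses equals $\Theta(G)h^\perp+(\Theta(G)-\Theta(1))\bar h$. The case $j=0$ thus follows from (i), because $G\to1$ in measure. Since $|\Theta(G)h|\le C\min(|h|,1/\eps)$, the inequality \eqref{Flat} gives an $L^1$ bound for every $j$, and we interpolate.

(iii) Write $\bar h=\sum_ia_i(t,x)\xi_i(w)$ in a basis of $\cN$. Choose $\zeta_i\in C_c^\infty(B_1)$ such that $\int\zeta_i\xi_j\,\dd w=\delta_{ij}$, and set
$$
a_i^s(t,x)=\int\bar h(t+\eps s,x+sw,w)\zeta_i(w)\,\dd w\,.
$$
An integration by parts in $w$ shows that $\|\grad_xa_i^s\|_{L^2(Q_T)}\le C/s$. By (ii), $g^\flat-\bar h\to0$ in $L^2(Q_{T+1}\times B_1)$, so that \eqref{Shift} gives $\|a_i-a_i^s\|_{L^1(Q_T)}\le Cs+o(1)$. Hence, uniformly in $y$,
$$
\|a_i(t,x+y)-a_i(t,x)\|_{L^1(Q_T)}\le C(s+|y|/s)+o(1)\,.
$$
Since $a_i^2$ is uniformly integrable, this asymptotic equicontinuity in $x$ also holds in $L^2(Q_T)$, which is (iii).
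\end{proof}

\subsubsection{Step 3: Incompressibility condition, viscosity and convection terms}

Let $q_\infty$ be a weak limit of $q$ in $L^2(\dd\mu\dd x\dd t)$. Like $q$, it is symmetric in $w,w_*$, and odd under the exchange of primed and unprimed velocities. The factor $\gamma\sqrt G$ is bounded and tends to $1$ in measure. Passing to the limit in \eqref{Ren}--\eqref{Source}, we get
$$
\Div_x\la w\phi g\ra=2\lA\phi q_\infty\rA=\tfrac12\lA[\phi]q_\infty\rA
$$
for $\phi\in C_c(\bR^3)$. By density, the first and last members are equal for all $\phi\in\cV+\cN$. The choices $\phi=1,w,\tilde A,\tilde B$, together with \eqref{Nu}, yield
\be\label{Visc}
\begin{gathered}
\Div_xu=0\,,\qquad\grad_x(\rho+\theta)=0\,,\\
\tfrac12\lA[\tilde A]q_\infty\rA=\nu(\grad_xu+(\grad_xu)^T)\,,\qquad\tfrac12\lA[\tilde B]q_\infty\rA=\tfrac52\nu'\grad_x\theta\,.
\end{gathered}
\ee
In particular, $\grad_xu$ and $\grad_x\theta$ belong to $L^2(Q_T)$.

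For a polynomial $\xi(w)$, set $\xi^R=\xi\one_{|w|\le R}$ and $\cM_n(\xi)=\la\xi^Rg^\flat\ra$. By Proposition \ref{P-Comp}(ii), $\cM_n(\xi)=\la\xi\bar h\ra+o(1)_{L^2}$.

\begin{proposition}\label{P-Cons}
For $\zeta=A$ or $B$,
\be\label{Flux}
\tfrac1\eps\cM_n(\zeta)=\tfrac12\la\zeta\bar h^2\ra-\tfrac12\lA[\tilde\zeta]q\rA+o(1)_{L^1}\,.
\ee
For $\xi\in\cN$,
\be\label{Cons}
\d_t\cM_n(\xi)+\tfrac1\eps\Div_x\cM_n(w\xi)=\cF_n(\xi)+o(1)_{L^1}\,,
\ee
where $\cF_n(\xi)=2\int\xi^R(w)\gamma\sqrt X\,r\,\dd m$.
\end{proposition}

\begin{proof}
In \eqref{Flux}, the truncation $|w|\le R$ can be removed, because $|g^\flat|\le C/\eps$ and $e^{-R^2/4}$ is smaller than every power of $\eps$. One has $g^\flat=h+\eps\Theta(G)h^2$, where $\Theta$ is as in Proposition \ref{P-Comp}(ii) and $\Theta(1)=\frac14$. Hence
$$
\tfrac1\eps\la\zeta g^\flat\ra=\tfrac1\eps\la\zeta h\ra+\tfrac14\la\zeta\bar h^2\ra+o(1)_{L^1}\,.
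$$
By \eqref{Tilde} and \eqref{Id},
$$
\tfrac1\eps\la\zeta h\ra=\tfrac18\lA[\tilde\zeta](h'h'_*-hh_*)\rA-\tfrac12\lA[\tilde\zeta]q\rA\,.
$$
Now $[\tilde\zeta]\in L^2(\dd\mu)$, and $\lA\phi^2\psi_*^2\rA\le C\la(1+|w|)\phi^2\ra\la(1+|w|)\psi^2\ra$. By Proposition \ref{P-Comp}(i), we may therefore replace $h$ by $\bar h$ in the quadratic term, up to $o(1)_{L^1}$. Since $[\bar h]=0$, one has $\bar h'\bar h'_*-\bar h\bar h_*=\frac12[\bar h^2]$. That term becomes $\frac14\la\zeta\bar h^2\ra$, and \eqref{Flux} follows.

For \eqref{Cons}, integrate \eqref{Ren} against $\xi^RM/\eps$. The terms containing $q^2$ and $r^2$ are $O(\eps R^2)_{L^1}$. Apart from $\cF_n(\xi)$, there remains
$$
\tfrac2\eps\lA\xi^R\gamma\sqrt{GG_*}\,q\rA=\tfrac2\eps\lA\xi^Rq\rA+\lA\xi^R(\Theta_1(G)h+\gamma\sqrt G\,h_*)q\rA\,,
$$
where $\Theta_1(G)=(\gamma\sqrt G-1)/(\sqrt G-1)$. The first term on the right is $o(1)_{L^2}$, because $\lA\xi q\rA=0$. By Proposition \ref{P-Comp}(i)--(ii), the three functions
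$$
\xi^R\Theta_1(G)h-\xi\bar h\,,\qquad\xi^R\gamma\sqrt G\,h^\perp_*\,,\qquad(\xi^R\gamma\sqrt G-\xi)\bar h_*
$$
tend to $0$ in $L^2(\dd\mu\dd x\dd t)$. The second term is thus $\lA\xi(\bar h+\bar h_*)q\rA+o(1)_{L^1}$. Finally,
$$
\lA\xi(\bar h+\bar h_*)q\rA=\tfrac12\lA(\xi+\xi_*)(\bar h+\bar h_*)q\rA=0\,,
$$
since both factors in parentheses are unchanged by a collision, while $q$ changes sign.
\end{proof}

\subsubsection{Step 4: A bounded minorant for the dispersed phase}

For $|v|\le R$ one has $\eps|v|\le1$. Assumption (A3) and \eqref{gh} then give
\be\label{Compr}
\tfrac1\eta\cD(1,f)\le C_0+a\,,\qquad a(t,x):=C\int(1+|w|^2)|f-M|\,\dd w=O(\eps)_{L^1}\,.
\ee

\begin{proposition}\label{P-Minor}
For each $K\in\mathbf N$, there is a function $F_n^K$ which vanishes for $|v|>R$, satisfies
$$
0\le F_n^K\le\min(F_n,Ke^{C_0t})\,,
$$
and solves, in the sense of distributions for $|v|<R$,
\be\label{Kill}
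(\d_t+v\cdot\grad_x+a)F_n^K=\tfrac1\eta\cD(F_n^K,f)\,,\qquad F_n^K|_{t=0}=\min(F_n^{in},K)\,.
\ee
\end{proposition}

\begin{proof}
Let $\ell=a+\frac1\eta\iint f\,k(z,\dd z')\dd w$. This function is locally integrable, hence locally integrable along a.e.\ characteristic. For $\Phi\ge0$, set $\cT\Phi=0$ if $|v|>R$, and otherwise
$$
\cT\Phi(t)=\min(F_n^{in},K)e^{-\int_0^t\ell}+\frac1\eta\int_0^te^{-\int_s^t\ell}\,\cD^+(\Phi,f)(s)\,\dd s\,,
$$
where all functions are evaluated along the characteristic. The map $\cT$ preserves order. By Definition \ref{D-Ren}(i), $F_n$ satisfies the same formula with $\ell-a$ in place of $\ell$ and with the data $F_n^{in}$. Hence $\cT F_n\le F_n$. By \eqref{Compr}, $\frac1\eta\cD^+(1,f)\le\ell+C_0$ for $|v|\le R$, so that $\cT(Ke^{C_0t})\le Ke^{C_0t}$.

The iterates $\cT^j0$ therefore increase to a fixed point $F_n^K$ with the stated bounds. Since $F_n^K$ is bounded, with bounded support in $v$, all the terms in \eqref{Kill} are integrable, and \eqref{Kill} follows.
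\end{proof}

\subsubsection{Step 5: Asymptotic deflection term}

We denote by $e_n(t,x)\ge0$ various sequences which are $o(1)_{L^1}$. We write $\bar h(z)$ and $g(z)$ for the polynomials $\bar h(t,x,\cdot)$ and $g(t,x,\cdot)$ evaluated at $z$.

\begin{lemma}\label{L-Mom}
Let $\Phi(z,z')$ be continuous, and set $J(z)=\int\Phi(z,z')k(z,\dd z')$.

(i) If $|\Phi|\le C(1+|z|+|z'|)^2$, then for $v$ in any fixed ball,
$$
\Big|\int_{|w|\le R}f(w)J(w-\eps v)\,\dd w-\iint\Phi\,\dd\lambda_0\Big|\le e_n\,.
$$

(ii) If $\Phi$ is antisymmetric and $|\Phi|\le C(1+|z|+|z'|)$, then for all $v$,
$$
\Big|\frac1\eps\int f(w)J(w-\eps v)\,\dd w-\iint(\bar h(z)-v\cdot z)\Phi\,\dd\lambda_0\Big|\le(1+|v|^2)e_n\,.
$$
\end{lemma}

\begin{proof}
In case (i), $|J(z)|\le C(1+|z|)^3$ by (A2). Replacing $f$ by $M$ costs at most $CRa$. The integral of $M(z+\eps v)J(z)$ over $|z+\eps v|\le R$ converges to $\iint\Phi\,\dd\lambda_0$ by (A4), locally uniformly in $v$.

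In case (ii), $|J(z)|\le C(1+|z|)^2$. By \eqref{gh}, we may replace $f$ by $M(1+\eps\bar h)$. Taylor's formula when $\eps|v|\le1$, and the bound on $J$ when $\eps|v|>1$, give
$$
\begin{aligned}
\frac1\eps\int M(z+\eps v)J(z)\,\dd z&=\frac1\eps\int MJ\,\dd z-\int(v\cdot z)MJ\,\dd z+O(\eps|v|^2)\,,\\
\int(M\bar h)(z+\eps v)J(z)\,\dd z&=\int\bar hMJ\,\dd z+O(\eps(1+|v|^2)\|h\|)\,.
\end{aligned}
$$
By antisymmetry, $\int MJ\,\dd z=\iint(M/M_\eta-1)\Phi\,\dd\lambda_\eta=O(\eta)=o(\eps)$. The other integrals converge by (A4).
\end{proof}

\begin{proposition}\label{P-Defl}
The statement on $F_n$ in Theorem \ref{T-Main}(a) holds. For each $K$, the sequence $F_n^K$ converges weakly to a solution $F^K$ of the first equation in \eqref{VNS}, and $F^K\le F$. As $K\to\infty$, one has $F^K\to F$ and $F^K|_{t=0}\to F^{in}$ in $L^1$.
\end{proposition}

\begin{proof}
Fix $K$, and let $\phi\in C_c^\infty(B_V)$. By \eqref{Sym},
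$$
\frac1\eta\int\phi\,\cD(F_n^K,f)\,\dd v=\frac1\eta\int\big(\delta\,(z-z')\cdot\grad\phi(v)+\Xi\big)F_n^K(v)f(w)\,\dd m\,,
$$
where $\Xi=\phi(v'')-\phi(v)-\delta(z-z')\cdot\grad\phi(v)$.

For $|w|>R$, we use $|\Xi|\le C\delta|z-z'|$. Since $\int F_n^K\dd v\le CR^3$, this region contributes $O(\eps R^3)_{L^1}$, by (A2) and \eqref{Tail}. For $|w|\le R$, we use
$$
\Xi=\tfrac12\delta^2(z-z')^{\otimes2}:\grad^2\phi(v)+O(\delta^3|z-z'|^3)\,.
$$
Since $\delta^3/\eta=O(\eps)$, the cubic term contributes $O(\eps R^7)_{L^1}$. Moreover, $\eps\delta/\eta\to1$ and $\delta^2/\eta\to\si$. Lemma \ref{L-Mom} and \eqref{Iso} give
\be\label{Defl}
\Big|\frac1\eta\int\phi\,\cD(F_n^K,f)\,\dd v-\ka\int F_n^K\big((\la w\bar h\ra-v)\cdot\grad\phi+\si\Delta\phi\big)\dd v\Big|\le\|\phi\|_{C^3}\,e_n\,,
\ee
where $e_n$ depends on $K$ and $V$, but not on $\phi$.

By \eqref{Kill} and \eqref{Defl}, Theorem \ref{T-Avg} applies to $F_n^K$ with $j=5$. Extract a subsequence such that, for every $K$, the sequences $F_n^K$ and $\min(F_n^{in},K)$ converge weakly-$*$ in $L^\infty$, to $F^K$ and $F^{K,in}$ respectively. The velocity averages of $F_n^K$ against test functions converge strongly in $L^2(Q_T)$, while $\la w\bar h\ra\wto u$ in $L^2(Q_T)$ and $aF_n^K\to0$ in $L^1_{loc}$. Hence $F^K$ solves the first equation in \eqref{VNS}, with the data $F^{K,in}$.

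We claim that $F^K$ conserves mass. Test its equation with a cutoff function of $v/V$. The error is bounded by
$$
\frac CV\int_{Q_T}\int_{V<|v|<2V}(|u|+|v|+\si)F^K\,\dd v\dd x\dd t\,.
$$
By \eqref{Bounds}, the mass of $F^K$ in this shell is $O(V^{-2})$. The integral of $|u|^2F^K$ over the shell is $O(V^3)$, since $F^K$ is bounded. By the Cauchy-Schwarz inequality, the error is $O(V^{-1/2})$, which proves the claim.

Now $F_n^K\le F_n$, the mass of $F_n$ is conserved, and both sequences are tight by \eqref{Bounds}. Therefore
$$
\lim_{n\to\infty}\|F_n-F_n^K\|_{L^1(Q_T\times\bR^3)}=T\|F^{in}-F^{K,in}\|_{L^1}\le T\sup_n\|(F_n^{in}-K)_+\|_{L^1}\,.
$$
The right hand side tends to $0$ as $K\to\infty$, by \eqref{Data} and the Dunford-Pettis theorem. The weak convergence of $F_n^K$ and the strong convergence of its averages thus pass to $F_n$. The bound on the second moment allows all weights $\zeta=o(|v|^2)$.
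\end{proof}

\subsubsection{Step 6: Asymptotic friction term}

The entropy production controls $F_n$, not its minorant, so that \eqref{Defl} does not determine the force acting on the gas. For $\Phi\in C_c(\bR^3\times\bR^3)$, and for a smooth function $\phi(t,x,v)$ which is either compactly supported in $v$ or independent of $v$, set
$$
W_n[\phi\Phi]=2\int\phi(t,x,v)\Phi(z,z')\,\gamma\sqrt X\,r\,\dd m\,.
$$

\begin{lemma}\label{L-Fric}
If $\Phi$ is symmetric, then $W_n[\Phi]\to0$ in $L^1(Q_T)$. If $\Phi$ is antisymmetric, then, weakly in $L^1(Q_T)$,
\be\label{WLim}
W_n[\phi\Phi]\wto-\int F\iint\big(2\phi\,(g(z)-v\cdot z)+\si(z-z')\cdot\grad_v\phi\big)\Phi\,\dd\lambda_0\,\dd v\,.
\ee
\end{lemma}

\begin{proof}
Since $\gamma^2f\le2M$, one has $|W_n|^2\le C\int r^2\dd m\int F_n\dd v$. The first factor is bounded in $L^1(Q_T)$, and the second converges in $L^1(Q_T)$. Hence $W_n$ is uniformly integrable.

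For a.e.\ $(t,x)$, the integral $I_n=\frac1\eps\int\phi\Phi(X''-X)\dd m$ converges absolutely. Using $X''-X=\eps^2r^2+2\eps r\sqrt X$ and $\int(1-\gamma)^2f\dd w\le C\eps^2\|h\|^2$, we get
$$
|I_n-W_n|\le C\eps\int r^2\dd m+C\eps\|h\|\Big(\int r^2\dd m\int F_n\dd v\Big)^{1/2}\,.
$$
Each factor on the right is bounded in measure, so that $I_n-W_n\to0$ in measure. If $\Phi$ is symmetric and $\phi=1$, then $I_n=0$ by \eqref{Sym}, and Vitali's theorem gives the first assertion.

If $\Phi$ is antisymmetric, \eqref{Sym} gives
$$
\begin{aligned}
I_n&=-\frac1\eps\int(\phi(v)+\phi(v''))\Phi X\,\dd m\\
&=-\int\Big(\frac2\eps\phi+\frac\delta\eps(z-z')\cdot\grad_v\phi\Big)\Phi X\,\dd m+O\Big(\eps\int F_n\dd v\int f\dd w\Big)\,.
\end{aligned}
$$
Let $Z$ be the right hand side of \eqref{WLim}, and let $Z_n$ be the same expression with $F_n,\bar h$ in place of $F,g$. Since $\delta/\eps\to\si$, Lemma \ref{L-Mom} shows that $I_n-Z_n\to0$ in measure. Thus $W_n-Z_n\to0$ in measure.

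Let $W$ be a weak limit point of $W_n$. By Egorov's theorem, along a subsequence, there are sets $E\subset Q_T$ of almost full measure with the following properties. On $E$, the difference $W_n-Z_n$ tends to $0$ uniformly, and the finitely many averages of $F_n$ occurring in $Z_n$ converge uniformly to bounded limits. Since $\bar h\wto g$ in $L^2$, we get $Z_n\wto Z$ in $L^2(E)$. Hence $W=Z$ on each such $E$, and therefore a.e.
\end{proof}

\begin{proposition}\label{P-Fric}
The functions $uF$ and $\ka'\theta F$ are integrable on $Q_T\times\bR^3$. Weakly in $L^1(Q_T)$,
$$
\cF_n(1)\wto0\,,\qquad\cF_n(w)\wto\ka\int(v-u)F\,\dd v\,,\qquad\cF_n(\tfrac12|w|^2)\wto-\ka'\theta\int F\,\dd v\,.
$$
Moreover, for each $t>0$,
\be\label{Diss}
\ka\int_{Q_t}\int\frac{|(v-u)F+\si\grad_vF|^2}F\,\dd v\dd x\dd s\le\varliminf_{n\to\infty}2\int_{Q_t}\int r^2\,\dd m\dd x\dd s\,.
\ee
\end{proposition}

\begin{proof}
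Let $\chi$ be a continuous, compactly supported function of $|z|^2+|z'|^2$, with values in $[0,1]$, equal to $1$ for $|z|^2+|z'|^2\le L^2$. Let $\ka_\chi$ and $\ka'_\chi$ be defined by \eqref{Kappa} with $\chi\lambda_0$ in place of $\lambda_0$. For $\xi\in\cN$,
$$
|\xi^R(w)-\chi\xi(z)|\le(\one_{|w|>R}+1-\chi)|\xi(w)|+C_\chi\,\chi\,\eps|v|(1+|w|)\,,
$$
and $(1-\chi)^2\le(|z|+|z'|)/L$. By the Cauchy-Schwarz inequality, (A2) and \eqref{Bounds},
$$
\varlimsup_{n\to\infty}\|\cF_n(\xi)-W_n[\chi\xi(z)]\|_{L^1(Q_T)}\le CL^{-1/2}\,.
$$
Split $\chi\xi(z)$ into its symmetric and antisymmetric parts. Lemma \ref{L-Fric} gives
$$
W_n[\chi\xi(z)]\wto-\int F\iint(g(z)-v\cdot z)(\xi(z)-\xi(z'))\chi\,\dd\lambda_0\,\dd v\,.
$$
For $\xi=1$, $w$ and $\frac12|w|^2$, this limit equals $0$, $\ka_\chi\int(v-u)F\dd v$ and $-\ka'_\chi\theta\int F\dd v$ respectively, by (A1). These functions belong to $L^1(Q_T)$, being weak limits in that space. Taking $L$ large proves the integrability, and letting $L\to\infty$ proves the three limits.

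Next, let $\phi(s,x,v)$ be a smooth vector field, compactly supported in $v$, and set $\Psi=\chi\,\phi\cdot(z-z')$. Then
$$
2\int r^2\dd m\ge W_n[\Psi]-\tfrac12\int\Psi^2\gamma^2X\,\dd m\,.
$$
In the last term, $\gamma^2f$ can be replaced by $M$ up to $o(1)_{L^1}$. Indeed, $\la|\gamma^2G-1|\ra$ is bounded and tends to $0$ in measure, while $\int F_n\dd v$ is uniformly integrable. By (A4), \eqref{Iso} and \eqref{WLim}, and after letting $L\to\infty$, the right hand side of \eqref{Diss} is at least
$$
\ka\int_{Q_t}\int\big(2\phi\cdot(v-u)-2\si\Div_v\phi-|\phi|^2\big)F\,\dd v\dd x\dd s\,.
$$
By the Riesz theorem in $L^2(F\dd v\dd x\dd s)$, the supremum over $\phi$ is the left hand side of \eqref{Diss}.
\end{proof}

\subsubsection{Step 7: End of the proof of Theorem \ref{T-Main}}

\emph{The Vlasov equation.} Since $|uF^K|\le|uF|\in L^1$, we can let $K\to\infty$ in Proposition \ref{P-Defl}. Thus $F$ solves the first equation in \eqref{VNS}, with the data $F^{in}$.

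\smallskip
\emph{The fluid equations.} Set
$$
u_n=\cM_n(w)\,,\qquad p_n=\cM_n(\tfrac13|w|^2)\,,\qquad s_n=\cM_n(\tfrac12(|w|^2-5))\,.
$$
These sequences are bounded in $L^\infty_tL^2_x$, and converge weakly to $u$, $\rho+\theta$ and $\frac32\theta-\rho$ respectively. The balance laws \eqref{Cons} read
\be\label{Bal}
\begin{aligned}
\d_tu_n+\tfrac1\eps\grad_xp_n+\Div_x\tfrac1\eps\cM_n(A)&=\cF_n(w)+o(1)_{L^1}\,,\\
\d_tp_n+\tfrac5{3\eps}\Div_xu_n+\tfrac23\Div_x\tfrac1\eps\cM_n(B)&=\cF_n(\tfrac13|w|^2)+o(1)_{L^1}\,,\\
\d_ts_n+\Div_x\tfrac1\eps\cM_n(B)&=\cF_n(\tfrac12(|w|^2-5))+o(1)_{L^1}\,.
\end{aligned}
\ee
Computing the Gaussian moments in \eqref{Flux} gives
$$
\begin{aligned}
\tfrac1\eps\cM_n(A)&=A(u_n)-\tfrac12\lA[\tilde A]q\rA+o(1)_{L^1}\,,\\
\tfrac1\eps\cM_n(B)&=(s_n+p_n)u_n-\tfrac12\lA[\tilde B]q\rA+o(1)_{L^1}\,.
\end{aligned}
$$
In particular, both fluxes are bounded in $L^1(Q_T)$. Each Fourier coefficient of $\bP u_n$ and of $s_n$ is therefore bounded in $W^{1,1}(0,T)$. With Proposition \ref{P-Comp}(iii), this shows that $\bP u_n$ and $s_n$ converge strongly in $L^2(Q_T)$.

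The acoustic part is treated as in \cite{LM}. For fixed $N$, let $U=S_N(I-\bP)u_n$ and $P=S_Np_n$. Then $U$ is a gradient, and $U,P$ are bounded in $L^\infty_tC^1_x$. By \eqref{Bal},
$$
\eps\d_tU+\grad_xP=O(\eps)_{L^1}\,,\qquad\eps\d_tP+\tfrac53\Div_xU=O(\eps)_{L^1}\,.
$$
It follows that
$$
\begin{aligned}
\Div_x(U\otimes U)&=\grad_x(\tfrac12|U|^2-\tfrac3{10}P^2)-\tfrac35\eps\d_t(PU)+O(\eps)_{L^1}\,,\\
\Div_x(PU)&=-\eps\d_t(\tfrac12|U|^2+\tfrac3{10}P^2)+O(\eps)_{L^1}\,.
\end{aligned}
$$
By Proposition \ref{P-Comp}(iii), the high frequencies are uniformly small in $L^2(Q_T)$ as $N\to\infty$. Also $(I-\bP)u_n\wto0$, by \eqref{Visc}. Hence
$$
\bP\Div_xA(u_n)\to\bP\Div_x(u\otimes u)\,,\qquad\Div_x((s_n+p_n)u_n)\to\tfrac52\Div_x(\theta u)\,,
$$
against test functions in $C_c^\infty([0,T)\times\bT^3)$.

At $t=0$, the moment $\cM_n(\xi)$ is bounded in $L^2(\bT^3)$ for each $\xi\in\cN$. It differs from $\la\xi g_n^{in}\ra$ by $O(\eps R^2)$ in $L^1(\bT^3)$, because of \eqref{Tail} and of $|g_n-g^\flat|\le C\eps h^2$. Thus, along a subsequence, $\Pi g_n^{in}$ has a limit $g^{in}$, and $\cM_n(\xi)|_{t=0}\wto\la\xi g^{in}\ra$.

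We now pass to the limit in the first equation of \eqref{Bal}, tested with divergence-free fields, and in the third one, using \eqref{Visc} and Proposition \ref{P-Fric}. This gives the Navier-Stokes equation in \eqref{VNS} and the equation \eqref{Temp}, with the stated initial data. Integrating \eqref{Cons} in $x$ with $\xi=1$ shows that $\int\rho\,\dd x$ is conserved. This proves (b) and (d).

\smallskip
\emph{The energy inequality.} Let $\Sigma=\grad_xu+(\grad_xu)^T$. By \eqref{Tilde} and \eqref{Nu}, one has $\lA([\tilde A]:\Sigma)^2\rA=8\nu|\Sigma|^2$. Then \eqref{Visc} and the Cauchy-Schwarz inequality give $\nu|\Sigma|^2\le2\lA q_\infty^2\rA$. Since $\int|\Sigma|^2\dd x=2\int|\grad_xu|^2\dd x$,
$$
\nu\int_{Q_t}|\grad_xu|^2\le\varliminf_{n\to\infty}\int_{Q_t}\lA q^2\rA\,.
$$
For a bounded vector field $Y(t,x)$, the last inequality in \eqref{Elem} with $y=\eps Y\cdot w$ gives
$$
\fs\ge Y\cdot\la wg_n\ra-\eps^{-2}(e^{\eps^2|Y|^2/2}-1)\,,
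$$
and the right hand side converges weakly to $Y\cdot u-\frac12|Y|^2$. The kinetic energy and the entropy of $F_n$ are weakly lower semicontinuous, and the entropy is bounded below.

Multiply \eqref{HThm} by a nonnegative test function of $t$, integrate, and pass to the limit using these facts, \eqref{Diss} and Fatou's lemma. Taking the supremum over $Y$ gives \eqref{Energy}. The proof of Theorem \ref{T-Main} is complete. \qed

\section{Conclusions and Perspectives}\label{S-5}

The condition $\eta/\eps^2\to0$ of \cite{BDGR} cannot be relaxed to $\eta=O(\eps^2)$. If $\si>0$ and the limit in Theorem \ref{T-Main} also solved the Vlasov equation without diffusion, then $\Delta_vF=0$. Since $F$ is integrable, this forces $F=0$.

Our assumptions on the gas-particle interaction are not the assumptions (H1)--(H5) of \cite{BDGR}: we require the detailed balance condition in (A1), and the bound (A3). Some condition of thermal equilibrium is unavoidable. Consider the kernel \eqref{Ine} with a fixed $\beta$, and a sequence of solutions satisfying the hypotheses of the main theorem of \cite{BDGR}. The balance law for $|w|^2-5$ reads
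$$
\eps_n\d_t\la(|w|^2-5)g_n\ra+2\Div_x\la Bg_n\ra=\int|w|^2\cR(f_n,F_n)\,\dd w\,.
$$
The left hand side tends to $0$, since $g$ takes its values in $\cN$. Using $\int k_\eta\dd z'=|z|$, $\int|z'|^2k_\eta\dd z'=4|z|/\beta^2$ and $\la|w|^3\ra=4\la|w|\ra$, one finds that the right hand side tends to
$$
4(\beta^{-2}-1)\la|w|\ra\int F\,\dd v\,.
$$
For $\beta\ne1$, those hypotheses can therefore hold only if $F=0$. In this scaling, particles at a different temperature heat or cool the gas too much for it to remain within $O(\eps)$ of $M$.

Several questions are left open. Theorem \ref{T-Main} does not cover initial particle distributions which concentrate to a singular measure, as those of \cite{LX} do. It does not cover domains with boundaries, collisions between particles, or the regime $\eta/\eps^2\to\infty$. Finally, it gives no rate, and the convergence of the whole sequence follows only when the limit system has a unique solution in the class obtained here.

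\begin{thebibliography}{99}

\bibitem{BGL1}
C. Bardos, F. Golse, C.D. Levermore: \textit{Fluid dynamic limits of kinetic equations. I. Formal derivations}, J. Stat. Phys. \textbf{63} (1991), 323--344.

\bibitem{BGL2}
C. Bardos, F. Golse, C.D. Levermore: \textit{Fluid dynamic limits of kinetic equations. II. Convergence proofs for the Boltzmann equation}, Comm. Pure Appl. Math. \textbf{46} (1993), 667--753.

\bibitem{BDGR}
E. Bernard, L. Desvillettes, F. Golse, V. Ricci: \textit{A derivation of the Vlasov-Navier-Stokes model for aerosol flows from kinetic theory}, Commun. Math. Sci. \textbf{15} (2017), 1703--1741; arXiv:1608.00422.

\bibitem{BDGM}
L. Boudin, L. Desvillettes, C. Grandmont, A. Moussa: \textit{Global existence of solutions for the coupled Vlasov and Navier-Stokes equations}, Differential Integral Equations \textbf{22} (2009), 1247--1271.

\bibitem{Charles}
F. Charles: \textit{Kinetic modelling and numerical simulations using particle methods for the transport of dust in a rarefied gas}, AIP Conf. Proc. \textbf{1084} (2008), 409--414.

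\bibitem{DegLuc}
P. Degond, B. Lucquin-Desreux: \textit{The asymptotics of collision operators for two species of particles of disparate masses}, Math. Models Methods Appl. Sci. \textbf{6} (1996), 405--436.

\bibitem{DGR}
L. Desvillettes, F. Golse, V. Ricci: \textit{The mean-field limit for solid particles in a Navier-Stokes flow}, J. Stat. Phys. \textbf{131} (2008), 941--967.

\bibitem{DPL}
R.J. DiPerna, P.-L. Lions: \textit{On the Cauchy problem for Boltzmann equations: global existence and weak stability}, Ann. of Math. \textbf{130} (1989), 321--366.

\bibitem{DLM}
R.J. DiPerna, P.-L. Lions, Y. Meyer: \textit{$L^p$ regularity of velocity averages}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{8} (1991), 271--287.

\bibitem{GSR0}
F. Golse, L. Saint-Raymond: \textit{Velocity averaging in $L^1$ for the transport equation}, C. R. Acad. Sci. Paris, Ser. I \textbf{334} (2002), 557--562.

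\bibitem{GSR1}
F. Golse, L. Saint-Raymond: \textit{The Navier-Stokes limit of the Boltzmann equation for bounded collision kernels}, Invent. Math. \textbf{155} (2004), 81--161.

\bibitem{GSR2}
F. Golse, L. Saint-Raymond: \textit{The incompressible Navier-Stokes limit of the Boltzmann equation for hard cutoff potentials}, J. Math. Pures Appl. \textbf{91} (2009), 508--552.

\bibitem{Grad}
H. Grad: \textit{Asymptotic theory of the Boltzmann equation. II}, in ``Rarefied Gas Dynamics'' (Paris, 1962), vol. I, Academic Press, 1963, 26--59.

\bibitem{LevMas}
C.D. Levermore, N. Masmoudi: \textit{From the Boltzmann equation to an incompressible Navier-Stokes-Fourier system}, Arch. Ration. Mech. Anal. \textbf{196} (2010), 753--809.

\bibitem{LX}
S. Li, L. Xiong: \textit{A rigorous derivation of the Vlasov-Navier-Stokes model from multicomponent Boltzmann equations}, preprint arXiv:2608.27864 (2026).

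\bibitem{Lions}
P.-L. Lions: \textit{Compactness in Boltzmann's equation via Fourier integral operators and applications. III}, J. Math. Kyoto Univ. \textbf{34} (1994), 539--584.

\bibitem{LM}
P.-L. Lions, N. Masmoudi: \textit{Une approche locale de la limite incompressible}, C. R. Acad. Sci. Paris, S\'er. I \textbf{329} (1999), 387--392.

\bibitem{LN}
Y.-L. Luo, J.-X. Nie: \textit{Global renormalized solutions to Boltzmann systems modeling mixture gases of monatomic and polyatomic species}, preprint arXiv:2601.07480 (2026).

\bibitem{PS}
B. Perthame, P.E. Souganidis: \textit{A limiting case for velocity averaging}, Ann. Sci. \'Ecole Norm. Sup. \textbf{31} (1998), 591--598.

\end{thebibliography}

\end{document}
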